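\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\loss}{loss}
\newcommand{\s}{\subseteq}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\zfc}{\textsf{\textup{ZFC}}}
\numberwithin{equation}{section}

\title{Large J\'onsson division rings in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A group or a ring is \emph{J\'onsson} if it has no proper subgroup, respectively subring, of full size. Shelah constructed an uncountable J\'onsson group. Po\'or and Rinot obtained groups with a bounded form of this property at all successors of regular cardinals.

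We show that J\'onsson groups of all these sizes occur as multiplicative groups of division rings. For every infinite regular cardinal $\lambda$ we construct, in $\zfc$, a division ring $D$ of size $\lambda^+$ with prescribed center, such that every $X\s D^\times$ of full size satisfies $X^n=D^\times$ for some integer $n$. In particular, there are arbitrarily large J\'onsson rings. The main tool is a one-relator amalgamation theorem for division rings, together with a linear substitute for malnormality that survives its transfinite iteration.
\end{abstract}
\maketitle

\section{Introduction}
Fix two primes $p$ and $q$. The union of the finite fields of order $p^{q^n}$ is an infinite field in which every proper subring is finite. Nothing like this happens for an uncountable commutative field, where half of a transcendence basis generates a proper subfield of full size. An infinite structure with no proper substructure of full size is called \emph{J\'onsson}. Such structures are hardest to find when they must obey the laws of a classical variety; see the survey \cite{Col96} and the introduction of \cite{DK20}.

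For groups the problem goes back to Kurosh. It was solved by Shelah \cite{She80}, and Corson \cite{Cor22} showed that J\'onsson groups exist in every size in which J\'onsson algebras do. Some of these groups are generated by their large subsets in boundedly many steps. To describe this we borrow a word from the title of \cite{COV23}. Write $X^n$ for the set of products of $n$ elements of $X$.

\begin{definition}
An infinite group $G$ is \emph{steep} if for every $X\s G$ of full size there is a positive integer $n$ with $X^n=G$. It is a \emph{Shelah group} if one $n$ works for all $X$.
\end{definition}

Shelah groups were first obtained from instances of the generalized continuum hypothesis \cite{She80,Ban22}. Corson, Olshanskii and Varghese \cite{COV23} gave a $\zfc$ example of size $\aleph_1$ in which the bound may depend on $X$ and inverses are allowed. Po\'or and Rinot \cite{PR25} then constructed in $\zfc$ a Shelah group of size $\lambda^+$ for every regular $\lambda$.

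The situation for rings has been different: we know of no published example of an uncountable J\'onsson ring, under any set-theoretic hypothesis. We construct such rings in all the sizes just mentioned. In our examples multiplication alone does the generating.

\begin{mainthm}\label{thma}
Let $\lambda$ be an infinite regular cardinal and $k$ a commutative field of size at most $\lambda$. There is a division ring $D$ of size $\lambda^+$, with center $k$, whose multiplicative group is steep.

In particular, $D$ is a J\'onsson ring and $D^\times$ is a J\'onsson group. There are such rings of size $\aleph_1,\aleph_2,\aleph_3,\ldots$, and of arbitrarily large size.
\end{mainthm}

\begin{mainthm}\label{thmb}
The same holds for singular $\lambda$ if $\square(\lambda^+)$ holds. Thus in the constructible universe every successor cardinal carries a division ring with a steep multiplicative group.
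\end{mainthm}

The groups above come from small cancellation quotients, and a division ring has no quotients to pass to. A relation must be built in at the moment two division rings are amalgamated, and it must be imposed on arbitrary rational expressions. Above $\aleph_1$ there is a further difficulty. One element has to enter uncountably many relations, so no control may be lost along the iteration. We replace malnormality by a condition that we call \emph{sparseness}. It says that a subspace of a vector space carries only linearly many relations of any fixed shape. The algebraic core of the paper is the following; Lemma~\ref{main} is the full statement, and $k$-regularity is defined in Section~\ref{sec2}.

\begin{mainthm}\label{thmc}
Let $H\s K$ and $H\s L$ be $k$-regular division algebras, with $H$ sparse in $L$. Let $y\in L\setminus H$ and $g\in H^\times$. Suppose that $u\in K$ has no positive power in $H$, and that $a\in K$ lies outside the division ring generated by $H$ and $u$. Then $K$ and $L$ have an amalgam over $H$ in which $K$ is sparse and $g$ is a product of copies of $y$, $u$ and $a$.
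\end{mainthm}

The plan of amalgamating along a filtration is Shelah's \cite{She80}. Steering it by a subadditive map and a strong coloring is the idea of Po\'or and Rinot \cite{PR25}, whose set-theoretic results we use as they stand. Our free constructions are Cohn's \cite{Coh95}, and dimension counts of the kind we use appear in Schofield's theory \cite{Sch85}. We handle them in the manner of Hrushovski's predimensions \cite{Hru93}. Our test for freeness is an algebraic form, with noncommuting coefficients, of the criterion of Mai, Speicher and Yin \cite{MSY19}. Lewin and Lewin \cite{LL78} embedded group algebras of torsion-free one-relator groups in division rings. A different problem of Kurosh, on algebraic division rings, is the subject of the recent preprint \cite{Ope26}.

We point out two things that are not proved here. Our $n$ depends on $X$, and we do not know whether $D^\times$ is a Shelah group. The method also says nothing about limit cardinals, or about $\aleph_{\omega+1}$ in $\zfc$.

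\subsection{Organization of this paper}
Section~\ref{sec2} fixes notation and develops the dimension theory of free constructions. Section~\ref{sec3} proves the amalgamation lemma. Section~\ref{sec4} records what we need from set theory. Section~\ref{sec5} carries out the construction.

\section{Preliminaries}\label{sec2}
\subsection{Notation and conventions}
A commutative field $k$ is fixed. From now on \emph{field} means a division ring that is a $k$-algebra. Derivations are $k$-linear, and $k$ acts centrally on bimodules. We write $K(A)$ for the subfield generated by $K$ and $A$.

Vector spaces are right spaces. Every statement has a mirror image for left spaces, which we use freely. Ambient spaces, denoted $X$, are arbitrary, but \emph{their subspaces are finite-dimensional over the field named}. For $A\s X$, the $K$-span of $A$ is $AK$ and its dimension is $|A|_K$. The symbol $\dim$ refers to $k$. For $H\s L$ and an $H$-subspace $N$ of an $L$-space, put
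\[\df_{L/H}(N)=|N|_H-|N|_L,\qquad \varphi_{L/H}(N)=|N|_H-2|N|_L.\]
The first is the dimension of the kernel of $N\otimes_HL\to X$. It is increasing and supermodular in $N$. The \emph{support} of an element of $N\otimes_HL$ is the least $N'$ such that $N'\otimes_HL$ contains it. An \emph{$L$-pair} is a pair $(x,xl)$ with $l\in L\setminus H$.

\begin{lemma}\label{elem}
\begin{enumerate}
\item Let $\Z$ be an $L$-subspace of $N\otimes_HL$. The supports of dimension at most $p$ of elements of $\Z$ span a space of dimension at most $p|\Z|_L$.
\item If $N'$ is spanned by $N$ and some $L$-pairs, then $\varphi_{L/H}(N')\ge\varphi_{L/H}(N)$. Equivalently, $|N'|_H-|N|_H\le2(\df_{L/H}(N')-\df_{L/H}(N))$.
\item If $\Z$ is an $L$-subspace of $E\otimes_kL$ and $U$ is a $k$-subspace of $L$, then $\dim(\Z\cap(E\otimes_kU))\le|\Z|_L\dim U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Add the supports one at a time. Each support that enlarges the current sum $N'$ also enlarges $\Z\cap(N'\otimes_HL)$.

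(2) Add one pair $(x,xl)$. If the $H$-dimension grows by $2$, the $L$-dimension grows by at most $1$. Otherwise $x(h+lh')\in N$ for some $(h,h')\ne(0,0)$ in $H^2$, so $x\in NL$.

(3) The space $\Z$ projects injectively to some $|\Z|_L$ coordinates.
\end{proof}

For $H\s M$ we let $d:M\to M\otimes_HM$ be the derivation $dz=z\otimes1-1\otimes z$. Its kernel is $H$. An element $\tau=\sum_{l=1}^rx_l\otimes x'_l$ of $M\otimes_kM$ acts on bimodules by $\tau\cdot\omega=\sum x_l\omega x'_l$. We always take $r$ minimal and call it the \emph{rank}. The $x_l$ and the $x'_l$ then span $r$-dimensional $k$-spaces, the \emph{left} and \emph{right supports} of $\tau$.

\begin{lemma}\label{pivot}
Let $H\s L\s M$ and $z_1,\dots,z_n\in L\setminus H$. Suppose that $\sum_sx_s(dz_s)x'_s=0$ in $M\otimes_HM$. Then the dimensions of the right $L$-span of the $x_s$ and of the left $L$-span of the $x'_s$ add up to at most $n$.
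\end{lemma}
\begin{proof}
This is a vanishing sum of $2n$ simple tensors. By Sylvester's rank inequality, the $H$-dimensions of the spans of $\{x_s,x_sz_s\}$ and of $\{x'_s,z_sx'_s\}$ add up to at most $2n$. If some of the $x_s$ are $L$-independent, then these $x_s$ together with the corresponding $x_sz_s$ are $H$-independent. The same holds on the other side.
\end{proof}

\subsection{Free constructions}
We quote the following from \cite[Chapters 4 and 5]{Coh95}.

\begin{fact}\label{cohn}
Let $R$ be the ring coproduct $K*_HL$ of fields, or $K*_kk\langle x_1,\dots,x_n\rangle$. Then $R$ is a fir. It embeds in a field $M$ that it generates, and $R\to M$ is the universal homomorphism inverting all full matrices. Moreover, two fields generated by homomorphic images of $R$, in which the same matrices over $R$ become singular, are isomorphic over $R$.
\end{fact}

In the first case we write $M=K\circ_HL$. A derivation of $R$ into an $M$-bimodule $\Omega$ extends to $M$, because full matrices stay invertible in the square-zero extension $M\ltimes\Omega$. In particular, derivations of $K$ and $L$ that agree on $H$ have a common extension to $K\circ_HL$.

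A tuple $\bar b$ in a field $M\supseteq K$ is \emph{free over $K$} if $\sum\tau_j\cdot db_j=0$ in $M\otimes_KM$ implies that all $\tau_j=0$. This does not depend on the ambient field. Every derivation vanishing on $K$ factors through $d$. So it is equivalent to ask that no nonzero $\bar\tau$ satisfy $\sum\tau_j\cdot\partial b_j=0$ for all such derivations $\partial$. The following are immediate.
\begin{itemize}
\item The letters $x_j$ in Fact~\ref{cohn} are free over $K$. An element transcendental over $k$ is free over $k$.
\item A tuple free over $K$ is free over every subfield of $K$.
\item If $\bar b$ is free over $K$ and $\bar c$ is free over $K(\bar b)$, then $(\bar b,\bar c)$ is free over $K$.
\end{itemize}

\begin{lemma}\label{coprod}
Let $M=K\circ_HL$.
\begin{enumerate}
\item The map $M\otimes_HM\to(M\otimes_KM)\oplus(M\otimes_LM)$ is injective.
\item A tuple from $L$ that is free over $H$ is free over $K$.
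\item If $H\s H'\s L$, then $K(H')\cap L=H'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\partial:M\to M\otimes_HM$ vanish on $K$ and agree with $d$ on $L$. This derivation proves (2), and its analog with values in $M\otimes_{H'}M$ proves (3). For (1), note that $d-\partial$ vanishes on $L$. If $\sum x_l\otimes x'_l$ is in the kernel, then $\sum(\partial x_l)x'_l$, $\sum((d-\partial)x_l)x'_l$ and $\sum x_lx'_l$ all vanish. Hence $\sum x_l\otimes x'_l=\sum(dx_l)x'_l=0$.
\end{proof}

We treat two settings together. Let $X$ be an $M$-space.
\begin{itemize}
\item[(A)] $M=K\circ_HL$. A \emph{configuration} $\G$ consists of two \emph{vertex spaces}, a $K$-subspace $V$ and an $L$-subspace $W$ of $X$. Its \emph{edge space} is $V\cap W$, and $\delta(\G)=|V|_K+|W|_L-|V\cap W|_H$.
\item[(F)] $M=K(\bar b)$ with $\bar b$ free over $K$. A configuration $\G$ has one vertex space, a $K$-subspace $W$. Its edge spaces are $E_j=W\cap Wb_j^{-1}$, and $\delta(\G)=|W|_K-\sum\dim E_j$.
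\end{itemize}
In both settings $\delta$ is submodular under sums and intersections of configurations.

\begin{lemma}\label{euler}
Every configuration satisfies $\delta(\G)\ge|\G|_M$. If equality holds, then the $M$-span of $\G$ is presented by the vertex spaces, subject to the relations given by the edge spaces.
\end{lemma}
\begin{proof}
Consider the maps
\[(V\cap W)\otimes_HM\to(V\otimes_KM)\oplus(W\otimes_LM),\qquad\bigoplus_jE_j\otimes_kM\to W\otimes_KM,\]
given by $z\mapsto(z,-z)$ and by $x\otimes m\mapsto xb_j\otimes m-x\otimes b_jm$. They are injective, by Lemma~\ref{coprod}(1) and by freeness. Their cokernels have dimension $\delta(\G)$ and map onto the span of $\G$.
\end{proof}

\begin{lemma}\label{unique}
If $\bar b$ is free over $K$, then $K(\bar b)$ is isomorphic over $K$ to the universal field of $R=K*_kk\langle\bar x\rangle$, with $b_j$ corresponding to $x_j$.
\end{lemma}
\begin{proof}
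Put $M=K(\bar b)$. By Fact~\ref{cohn}, it suffices to show that the rank over $M$ of a matrix over $R$ is the same for all free tuples. Introduce new generators for the initial parts of monomials. Then any finitely presented $R$-module is presented by a $K$-space $W$ and relations $s(e)x_j=t(e)$ for $e\in E_j$, where the $E_j$ are $k$-spaces and $s,t:E_j\to W$ are $k$-linear. So we need the rank of
\[\bigoplus_jE_j\otimes_kM\to W\otimes_KM,\qquad e\otimes m\mapsto s(e)\otimes b_jm-t(e)\otimes m.\]
Passing to subsets of bases of the $E_j$, we only have to decide when such a map is injective. We claim that it fails to be injective exactly when some subspaces $E'_j\s E_j$ have images under $s$ and $t$ whose $K$-span has dimension less than $\sum\dim E'_j$. This condition does not mention $\bar b$, and it is clearly sufficient.

Conversely, let $\K\ne0$ be the kernel. Shrink the $E_j$ to the supports of $\K$, and shrink $W$ to the span of their images. The dual $E_j^*$ embeds in the left $M$-space dual to $\K$, with image $T_j$, say. Put $n=\sum\dim E_j$. The functionals on $W$ give $|W|_K$ independent left $K$-linear relations among bases of the $T_j$ and the $b_jT_j$. So these span a left $K$-space of dimension at most $2n-|W|_K$. By Lemma~\ref{euler}, that dimension exceeds $n$. Thus $|W|_K<n$.
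\end{proof}

\begin{lemma}\label{closure}
\begin{enumerate}
\item For every configuration $\G_0$ there is a least configuration $\G_1\supseteq\G_0$ with $\delta(\G_1)=|\G_0|_M$. We call it the \emph{closure} of $\G_0$.
\item Let $\G_0$ lie in an $M$-space $Y$, and let $s$ be the total dimension of the vertex spaces of its closure $\G_1$. Let $\PP$ be a configuration in $X$. By adding at most $s(\delta(\PP)-|\PP|_M)$ vectors to $\PP$, we can obtain a configuration that contains $\xi(\G_1)$ for every $M$-linear $\xi:Y\to X$ with $\xi(\G_0)\s\PP$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In setting (A), adding a vector of one vertex space to the other does not increase $\delta$. For finite $A\s X$, let $r(A)$ be the least $\delta$ of a configuration containing $A$. Then $r$ is increasing and submodular, and it is at most $1$ on singletons. So it is the rank function of a matroid, and $r(A)\ge|A|_M$.

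Consider the set of $m\in M$ such that $xm$ depends on $x$ in this matroid for all $x$. It contains $K$, and it contains $L$ or $\bar b$. It is closed under sums and products, and the exchange property makes it closed under inverses. So it is $M$, and therefore $r(A)=|A|_M$. This gives a configuration above $\G_0$ with $\delta=|\G_0|_M$. By submodularity, such configurations are closed under intersection.

(2) Suppose $\xi(\G_1)\not\s\PP$. Then $\G'=\G_1\cap\xi^{-1}(\PP)$ contains $\G_0$ and is smaller than $\G_1$. Counting vertex and edge dimensions gives
\[\delta(\PP+\xi(\G_1))-\delta(\PP)\le\delta(\G_1)-\delta(\G')<0.\]
Replace $\PP$ by $\PP+\xi(\G_1)$ and repeat. Lemma~\ref{euler} bounds the number of steps.
\end{proof}

A field $K$ is \emph{$k$-regular} if $F\otimes_kK$ is a field for every finite commutative field extension $F$ of $k$. In that case every element of $K\setminus k$ is transcendental over $k$. The property passes to subfields and to unions of chains.

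\begin{lemma}\label{regular}
In settings \textup{(A)} and \textup{(F)}, if the given fields are $k$-regular, then so is $M$.
\end{lemma}
\begin{proof}
Let $X$ be a right ideal of $F\otimes_kM$. Take an $F$-invariant $K$-subspace spanning $X$ over $M$. Its closure is $F$-invariant, so each of the vertex and edge dimensions is divisible by $[F:k]$. Hence so is $|X|_M$, and $X$ is zero or everything.
\end{proof}

\section{Building the amalgam}\label{sec3}
All fields in this section are $k$-regular.

\begin{definition}
We say that $H$ is \emph{sparse} in $L$ if the following condition and its mirror image hold. For every finite-dimensional left $H$-subspace $U$ of $L$ there is a constant $c$ such that
\[\dim\ker(N\otimes_HU\to X)\le c\,|N|_H\]
for all $L$-spaces $X$ and all $H$-subspaces $N\s X$.

An element $y\in L\setminus H$ is \emph{$c$-sparse} over $H$ if $\dim(N\cap Ny^{-1})\le c\df_{L/H}(N)$ for all such $N$, and the mirror inequality holds as well.
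\end{definition}

By Lemma~\ref{elem}(1), the kernel above is supported in a space of dimension at most a constant times $\df_{L/H}(N)$. So we may replace $|N|_H$ by $\df_{L/H}(N)$, after changing $c$. In particular, in a sparse extension every $y\in L\setminus H$ is $c$-sparse for some $c$. Such a $y$ commutes with no $z\in H\setminus k$, for otherwise $k[z]\s N\cap Ny^{-1}$ with $N=H+yH$. Hence \emph{no positive power of $y$ lies in $H$}. Note also that $k$ is sparse in every field.

To follow sparseness through an iteration we use the quantity
\[\Psi_{L/H}(N)=\df_{L/H}(N)+\max\{\varphi_{L/H}(P)\mid P\text{ an $H$-subspace of }N\}.\]
It lies between $\df_{L/H}(N)$ and $2\df_{L/H}(N)$.

\begin{definition}
Let $M$ be generated by subfields $K$ and $L$ that contain $H$. The square $(H,K,L,M)$ is:
\begin{itemize}
\item \emph{monotone} if $\Psi_{L/H}(N)\le\Psi_{M/K}(NK)$ for every $H$-subspace $N$ of a right $M$-space, and likewise on the left;
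\item \emph{conservative} if $K(H')\cap L=H'$ whenever $H\s H'\s L$, and $L(H')\cap K=H'$ whenever $H\s H'\s K$.
\end{itemize}
It is \emph{good} if it is monotone and conservative, $M$ is $k$-regular, and $K$ is sparse in $M$.
\end{definition}

For a positive integer $m$ and $0\le i\le6$, define the word
\[v_i(y,u)=yu^{im+1}\,yu^{im+2}\cdots yu^{im+m}.\]
The goal of this section is the next lemma, which contains Theorem~\ref{thmc}.

\begin{lemma}\label{main}
For every $c$ there is an integer $m(c)$ with the following property. Let $H\s K$, and let $H$ be sparse in $L$.
\begin{enumerate}
\item The square $(H,K,L,K\circ_HL)$ is good.
\end{enumerate}
Suppose also that $y\in L\setminus H$ is $c$-sparse, that $u\in K$ has no positive power in $H$, and that $m\ge m(c)$. Write $v_i=v_i(y,u)$.
\begin{enumerate}
\setcounter{enumi}{1}
\item In $K\circ_HL$, the tuple $(v_0,\dots,v_6)$ is free over $K$.
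\item If $a\in K\setminus H(u)$ and $g\in H^\times$, then there is a good square $(H,K,L,M)$ in which
\[g=av_1av_2av_3av_4av_5av_6av_0.\]
\end{enumerate}
\end{lemma}

\subsection{Free words}\label{sub31}
In this subsection $y$ and $u$ are as in Lemma~\ref{main}, and $X$ is a space over $K\circ_HL$. Implied constants depend only on $c$.

\begin{lemma}\label{amplify}
Every $k$-subspace $T$ of an $L$-space satisfies
\[\dim T-|T|_L\le c\,(|T+Ty|_H-2|T|_L).\]
\end{lemma}
\begin{proof}
Let $t_1,\dots,t_p\in T$ be an $L$-basis of $TL$, and let $T'$ be a complement in $T$ to their $k$-span. Put $q=\dim T'$ and $e=|T+Ty|_H-2p$. We must show that $q\le ce$, so assume $q>0$.

Let $S$ be a $k$-subspace of $L^q$ containing $k^q$. For $\bar x\in S^p$, let $f_{\bar x}:TL\to L^q$ be the $L$-linear map with $t_i\mapsto x_i$. Replacing $S$ by $S+f_{\bar x}(T)$ increases $|S+Sy|_H$ by at most $e$. We claim that for some $\bar x$ it increases $\dim S$ by $q$. Granting this, start with $S=k^q$ and repeat $n$ times. Since $\dim S\le c|S+Sy|_H$, we get $q+nq\le c(2q+ne)$ for all $n$, and so $q\le ce$.

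To prove the claim, consider the bilinear map $B:S^p\times T'\to L^q/S$ given by $B(\bar x,t)=f_{\bar x}(t)+S$. A nonzero $t=\sum t_il_i\in T'$ has some $l_i\notin k$. Lemma~\ref{euler} for the free extension $k(l_i)$ of $k$ gives $\dim(S+Sl_i)-\dim S\ge q$. So $B(\cdot,t)$ has rank at least $q$. We want $\bar x$ such that $B(\bar x,\cdot)$ is injective.

If $k$ is finite, each of the fewer than $|k|^q$ nonzero $t$ rules out a proportion at most $|k|^{-q}$ of the tuples, so such an $\bar x$ exists. If $k$ is infinite, we argue as in \cite{Fla62}. Take $B(\bar x,\cdot)$ of maximal rank, and suppose it kills some $t\ne0$. Its rank is then less than $q$, so some $B(\bar x',t)$ lies outside its image. For all but finitely many $\zeta\in k$, the map $B(\bar x+\zeta\bar x',\cdot)$ has larger rank, a contradiction.
\end{proof}

\begin{lemma}\label{family}
Let $(T_j)$ be a finite family of $k$-subspaces of $X$, and let the $e_j$ be distinct positive integers. Put $S=\sum T_j$, $S'=\sum T_jyu^{e_j}$ and $\beta=2\dim(S+S')-\dim S-\dim S'$.
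\begin{enumerate}
\item Both $|S|_L$ and $|Sy|_K$ are at least $\dim S-O(\beta)$.
\item There are subspaces $G_j\s T_j$ with $\sum\dim G_j\ge\sum\dim T_j-\dim S-\beta$ such that $Z=\sum(G_j+G_jyu^{e_j})$ has dimension $O(\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $N=SH+SyH$, $W=SL$ and $V=SyK=S'K$. Then $N\s W\cap(V+SK)$ and $|V+SK|_K\le|V|_K+\beta$. Lemma~\ref{euler} gives
\[|N|_H\le|V|_K+|W|_L+\beta.\]
Choose a $K$-basis of $V$ from the spaces $T_jy$. Its members, together with their multiples by the corresponding $u^{e_j}$, are $H$-independent and lie in $Sy+S'$. So $|N|_H\ge2|V|_K-\beta$. Together these give $|N|_H-2|W|_L\le3\beta$, and Lemma~\ref{amplify} yields $|W|_L\ge\dim S-3c\beta$. Finally $|N|_H\ge2|W|_L$, so $|V|_K\ge|W|_L-\beta$.

(2) Let $A=\bigoplus T_j$, and let $f:A\to S$ and $f':A\to S'$ be the natural maps, with kernels $\K$ and $\K'$. Their dimensions differ by at most $\beta$. Let $\Z$ be the kernel of the $k(u)$-linear map $A\otimes_kk(u)\to X$ sending $x\otimes l$ to $f(x)yl$. By (1), its dimension over $k(u)$ is at most $\dim\K+O(\beta)$. It contains $\K\otimes1$, and it contains $\sum x_j\otimes u^{e_j}$ for each $(x_j)\in\K'$.

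For $\zeta\in\{0,1\}$, let $\Z(\zeta)\s A$ consist of the values at $u=\zeta$ of the polynomial elements of $\Z$. Its dimension is that of $\Z$. Let $G_j$ consist of the $j$-th components of those elements of $\K'$ whose components with exponent less than $e_j$ vanish. Then $G=\bigoplus G_j$ has the same dimension as $\K'$. We have $\K+G\s\Z(0)$ and $\K+\K'\s\Z(1)$. Hence both $\K$ and $\K'$ have codimension $O(\beta)$ in $\K+\K'+G$. So $f(G)$ and $f'(G)$ have dimension $O(\beta)$.
\end{proof}

A \emph{chain} of length $\ell$ and width $r$ is a sequence of $r$-dimensional $k$-subspaces $T_1,\dots,T_\ell$ of $X$, with distinct positive exponents $e_1,\dots,e_\ell$, such that $T_{s+1}=T_syu^{e_s}$ for $s<\ell$.

\begin{lemma}\label{expand}
Take at most seven chains of length $m$ and widths $r_i\le r$, with all exponents distinct. Let $S$ be the sum of all their terms. Then $|S|_L$ and $|Sy|_K$ are at least $m\sum r_i-O(\sqrt m\,r)$.
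\end{lemma}
\begin{proof}
We first show that a chain of length $\ell$ and width $r'$ inside a $k$-space of dimension $n$ satisfies
\begin{equation}\label{weak}\ell r'=O(n).\end{equation}
We may assume that $\ell=4h+3$ with $h\ge1$, and index the chain by the integers $s$ with $|s|\le2h+1$. Let $n_t=\dim\sum_{|s|\le t}T_s$. For $h<t\le2h$, apply Lemma~\ref{family}(2) to the terms with $|s|\le t$. Here $\beta\le2(n_{t+1}-n_{t-1})$. Each $G_j$ lies in $Z$, so $(2t+1)r'-n-\beta\le(2t+1)O(\beta)$. Thus $r'\le n/(2h)+O(n_{t+1}-n_{t-1})$. Summing over $t$ proves \eqref{weak}.

Now apply Lemma~\ref{family} to all terms $T_j$ of the given chains. Here $\beta\le14r$. Let $P_j=T_j\cap Z\supseteq G_j$. The kernel of $\bigoplus P_j\to Z$ has dimension at most $\sum\dim T_j-\dim S$. Therefore
\begin{equation}\label{variation}\sum(\dim P_j-\dim G_j)\le\dim Z+\beta=O(r).\end{equation}
Put $\ell=\lceil\sqrt m\,\rceil$, and write $j+1$ for the successor of $j$ in its chain. Suppose $j$ has at least $\ell-1$ successors. Let $Q_j$ consist of the $x\in P_j$ whose next $\ell-1$ translates along the chain lie in $Z$. By \eqref{weak}, $\dim Q_j=O(r/\ell)$. The translate of $G_j$ lies in $P_{j+1}$, so
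\[\dim P_j-\dim Q_j\le\sum_{l<\ell}(\dim P_{j+l}-\dim G_{j+l}).\]
Sum over $j$, using \eqref{variation}, and bound $\dim P_j$ by $r$ for the last $\ell$ terms of each chain. We get $\sum\dim P_j=O(mr/\ell+\ell r)=O(\sqrt m\,r)$. Hence $\dim S\ge m\sum r_i-O(\sqrt m\,r)$, and Lemma~\ref{family}(1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{main}\textup{(2)}]
Let $M=K\circ_HL$, and let $\partial:M\to M\otimes_HM$ vanish on $K$ and agree with $d$ on $L$. Suppose $\sum\tau_i\cdot\partial v_i=0$, where $\tau_i$ has rank $r_i$ and $r=\max r_i>0$. The Leibniz rule turns this into a vanishing sum of $n=m\sum r_i$ terms $x(dy)x'$.

The left factors $x$ span the translates of the left support of $\tau_i$ by the prefixes of $v_i$ that precede an occurrence of $y$. These translates form seven chains, and the right factors form seven mirror chains. By Lemmas~\ref{pivot} and~\ref{expand}, $2n-O(\sqrt m\,r)\le n$. As $n\ge mr$, this is impossible for large $m$.
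\end{proof}

\subsection{Adding a relation}\label{sub32}
In this subsection we are given $H\s K$ and $H\s L$, a tuple $v_0,\dots,v_6\in L$ free over $H$, and elements $a\in K\setminus H$ and $g\in H^\times$. Let $K'=K(t_1,\dots,t_6)$ with $\bar t$ free over $K$. Put
\[p_0=1,\qquad p_j=p_{j-1}at_j\quad(1\le j\le6),\qquad w=p_6a.\]

The tuple $(\bar t,w)$ is free over $H$. To see this, let $\partial:K'\to K'\otimes_HK'$ agree with $d$ on $K$ and vanish on $\bar t$. Suppose $\tau\cdot\partial w=0$, where $\tau$ has rank $r>0$ and left support $T$. This is a sum of $7r$ terms $x(da)x'$. Each of the six edge spaces of $\sum_jTp_jK$ has dimension at least $r$, so by Lemma~\ref{euler} this space has dimension greater than $6r$. The same holds on the right, contradicting Lemma~\ref{pivot}. So $w$ is free over $H(\bar t)$.

It follows that $(\bar t,w^{-1}g)$ is free over $H$ too. By Lemma~\ref{unique} we may identify $C=H(\bar t,w)$ with $H(v_0,\dots,v_6)$, so that $t_j=v_j$ and $wv_0=g$. Let
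\[M=K'\circ_CL.\]
We call $(H,K,L,M)$ a \emph{relation square}. Its field $M$ is generated by $K$ and $L$, and it is $k$-regular. The arguments below use only that $C=H(\bar t,w)$ and $\bar t,w\in L\setminus H$. Since $w$ has a symmetric form, they apply on the left as well.

We begin by measuring how much the paths spelled by $w$ can collapse. Let $X$ be an $M$-space and $V$ a $K$-subspace. Let $N$ be an $H$-subspace that is its own closure for the free extension $C$ of $H$. Its edge spaces are $E_j=N\cap Nt_j^{-1}$ and $E=N\cap Nw^{-1}$, and $|N|_C=|N|_H-\sum\dim E_j-\dim E$. Put
\[\mu=|V|_K+|N|_C-|V+N|_{K'},\qquad\varepsilon=|V|_K+|N|_H-|V+N|_K.\]
Form the $K$-space
\[\tilde W=V\oplus(N\otimes_HK)\oplus(E\otimes_kK)^5.\]
For $x\in E$, let $\iota_0(x)=x\otimes1$ and $\iota_6(x)=xw\otimes a^{-1}$ in $N\otimes_HK$. For $1\le j\le5$, let $\iota_j(x)$ be $x\otimes1$ in the $j$-th copy of $E\otimes_kK$. Let $\pi:\tilde W\to X$ be the $K$-linear map that is the natural one on the first two summands and satisfies $\pi\iota_j(x)=xp_j$. Let $W$ be its image.

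For $1\le j\le6$, the $j$-th edge space of $W$, for $K'$ over $K$, contains $\hat E_j=E_j+Ep_{j-1}a$. Put
\[F_j=\{x\in E\mid xp_{j-1}a\in E_j\},\qquad f_j=\dim F_j,\qquad F=F_1\cap\dots\cap F_6.\]

\begin{lemma}\label{count}
In this notation:
\begin{enumerate}
\item $|W|_K-\sum\dim\hat E_j-|W|_{K'}\le\mu$.
\item $|\ker\pi|_K\le f_1+f_6+3\mu$.
\item $\varepsilon\le\mu+\dim F$ and $\varepsilon\le\frac32\mu$.
\item The $H$-span $Q_F$ of the $Fp_j$ and $Fp_ja$, for $0\le j\le6$, lies in $N$. It is spanned by $K$-pairs, it is also spanned by $L$-pairs, and $\df_{K/H}(Q_F)\ge3\dim F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s$ be the left side of (1), so that $s\ge0$ by Lemma~\ref{euler}. Since $\dim\hat E_j=\dim E_j+\dim E-f_j$, we have
\begin{equation}\label{slack}s=\mu+\sum_{j=1}^6f_j-|\ker\pi|_K.\end{equation}
For $1\le j\le5$, the space $(F_j+F_{j+1})p_j$ lies in $NK$. Hence $|\ker\pi|_K\ge\varepsilon+\sum_{j=1}^5\dim(F_j+F_{j+1})$. Put $F_0=F_7=E$, and for $0\le j\le6$ put $G_j=F_j\cap F_{j+1}$ and $\gamma_j=\dim G_j$. We obtain
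\begin{equation}\label{star}s+\varepsilon+\sum_{j=2}^5f_j-\sum_{j=1}^5\gamma_j\le\mu.\end{equation}
Intersecting a subspace of $F_j$ with $G_j$ costs at most $f_j-\gamma_j$ dimensions. So $\dim F\ge\gamma_1-\sum_{j=2}^5(f_j-\gamma_j)$, and \eqref{star} gives $s+\varepsilon\le\mu+\dim F$.

For $x\in G_j$, the $K$-pair $(xp_j,xp_ja)$ lies in $N$. Let $Q_0$ be the $H$-span of all these pairs. By Lemma~\ref{elem}(2), $|Q_0|_H\le2\df_{K/H}(Q_0)\le2\varepsilon$. If $x\in G_{j-1}\cap G_j$, then $xp_{j-1}a\in Q_0\cap Q_0t_j^{-1}$. Since $\bar t$ is free over $H$, Lemma~\ref{euler} gives
\begin{equation}\label{triple}\sum_{j=1}^6\dim(G_{j-1}\cap G_j)\le2\varepsilon.\end{equation}
In the same way, $6\dim F\le|Q_F|_H\le2\df_{K/H}(Q_F)\le2\varepsilon$. The pairs $(xp_{j-1}a,xp_j)$ and $(x,xw)$, for $x\in F$, are $L$-pairs spanning $Q_F$. This proves (4). As $\dim F\le\varepsilon/3$, it also proves (1) and (3).

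For $2\le j\le5$ we have $\gamma_{j-1}+\gamma_j\le f_j+\dim(G_{j-1}\cap G_j)$. Also $G_0\cap G_1=G_1$ and $G_5\cap G_6=G_5$. So \eqref{triple} gives $2\sum_{j=1}^5\gamma_j\le\sum_{j=2}^5f_j+2\varepsilon$. By \eqref{star}, $\sum_{j=2}^5f_j\le2\mu$. Now (2) follows from \eqref{slack}.
\end{proof}

\begin{lemma}\label{monotone}
Squares of the form $(H,K,L,K\circ_HL)$ are monotone, and so are relation squares. In a relation square, $\df_{K/H}(N)\le\frac32|N|_L$ for every $H$-subspace $N$ of an $M$-space.
\end{lemma}
\begin{proof}
Put
\[\loss(N)=\df_{L/H}(N)-\df_{M/K}(NK)=\df_{K/H}(N)-(|N|_L-|N|_M).\]
Directly from the definitions,
\begin{equation}\label{phi}\varphi_{M/K}(NK)=\varphi_{L/H}(N)+\df_{K/H}(N)-2\loss(N).\end{equation}
For $M=K\circ_HL$, Lemma~\ref{euler} applied to $(NK,NL)$ says that $\loss(N)\le0$ for all $N$. Monotonicity follows.

Now consider a relation square. Given $N'$, apply Lemma~\ref{count} with $V=0$ to the closure $N_0$ of $N'$ for $C$ over $H$. Lemma~\ref{euler} for $K'\circ_CL$ gives
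\[\mu=|N'|_C-|N'|_{K'}\le|N'|_L-|N'|_M.\]
Put $\eta=\df_{K/H}(N_0)-\df_{K/H}(N')\ge0$. By Lemma~\ref{count}(3), $\df_{K/H}(N')\le\frac32|N'|_L$, which is the last assertion of the lemma, and
\[\loss(N')+\eta\le\dim F.\]

Fix $N$. Choose $N'\s N$ with maximal loss $\ell\ge0$, and take $F$, $Q_F$ and $\eta$ for this $N'$. Choose $P\s N$ maximizing $\varphi_{L/H}$, and let $P^*=(P+Q_F)\cap N$.

Since $Q_F\s N_0$ is spanned by $K$-pairs, Lemma~\ref{elem}(2) shows that $N'$ has codimension at most $2\eta$ in $N'+Q_F$. So $P^*$ has codimension at most $2\eta$ in $P+Q_F$. Since $Q_F$ is spanned by $L$-pairs, it follows that $\varphi_{L/H}(P^*)\ge\varphi_{L/H}(P)-2\eta$. By supermodularity,
\[\df_{K/H}(P^*)\ge\df_{K/H}(Q_F\cap N')\ge3\dim F-\eta\ge3\ell+2\eta.\]
Now \eqref{phi} gives $\varphi_{M/K}(P^*K)\ge\varphi_{L/H}(P)+\ell$. This makes up for $\loss(N)\le\ell$.
\end{proof}

Sparseness of $K$ in $M$ does not follow from monotonicity, because $M$ has new elements. The next lemma is the main step towards it. Implied constants now depend on the fields and on the fixed coefficients, but never on $X$ or its subspaces.

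\begin{lemma}\label{local}
Fix $u_1,\dots,u_q,u'_1,\dots,u'_p\in K'$. There is a finite set $\Phi\s K'$ with the following property. Let $Z$ be a $C$-subspace and $V$ a $K$-subspace of an $M$-space $X$, and put $\nu=|Z|_C+|V|_K$. Let $\R\s Z^q\times V^p$ be a finite-dimensional $k$-space of solutions of
\[\sum x_iu_i+\sum x'_ju'_j=0.\]
Then there is an $H$-subspace $Q\s Z$ with $|Q|_H=O(\nu)$ such that, for every solution in $\R$, the element $\sum x_i\otimes u_i$ of $Z\otimes_CK'$ lies in $\sum_{f\in\Phi}Q\otimes f$.
\end{lemma}
\begin{proof}
Let $Y$ be the $K'$-space with generators $e_i,e'_j$ and the one relation $R_0=\sum e_iu_i+\sum e'_ju'_j$. We regard solutions as $K'$-linear maps $\xi:Y\to X$. Let $W_1$ be the closure of the $K$-span of the generators, for $K'$ over $K$, and let $A_1,\dots,A_6$ be its edge spaces. By minimality, $W_1$ is spanned by the $e_i$, the $e'_j$, and the vectors $\alpha$ and $\alpha t_j$, where $\alpha$ runs through a basis of $A_j$.

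Treat these vectors as formal generators. By Lemma~\ref{euler}, $Y$ is presented by them, subject to finitely many $K$-linear relations $R_1,\dots,R_h$ and the edge relations, which say that $\alpha$ times $t_j$ is $\alpha t_j$. So, modulo the edge relations, $R_0=\sum R_il_i$ for some $l_i\in K'$. None of this depends on $X$.

We may pass finitely many times to a subspace of $\R$ of codimension $O(\nu)$, which we call \emph{shrinking}. Indeed, we can put the $u_i$ in $\Phi$, and add to $Q$ the entries $x_i$ of a basis of a complement.

Let $N\s Z$ be the closure, for $C$ over $H$, of the $H$-span of all entries $x_i$ of members of $\R$. Use the notation of Lemma~\ref{count}. Then $\mu\le\nu$ and $\varepsilon=O(\nu)$. By Lemmas~\ref{closure}(2) and~\ref{count}(1), all the $\xi(W_1)$ lie in a $K$-space $W^+\supseteq W$ with $|W^+|_K-|W|_K=O(\nu)$. By Lemmas~\ref{euler} and~\ref{count}(1), $\hat E_j$ has codimension $O(\nu)$ in the $j$-th edge space of $W^+$. After shrinking, $\xi(A_j)\s\hat E_j$ for all $j$ and all $\xi\in\R$.

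For each basis vector $\alpha$ of $A_j$, write $\xi(\alpha)=z+xp_{j-1}a$ with $z\in E_j$ and $x\in E$ depending $k$-linearly on $\xi$. Lift the images of the formal generators to $\tilde W$ as follows:
\[e_i\mapsto x_i\otimes1,\quad e'_j\mapsto x'_j,\quad\alpha\mapsto z\otimes1+\iota_{j-1}(x)a,\quad\alpha t_j\mapsto zt_j\otimes1+\iota_j(x).\]
Evaluating $R_i$ on these lifts gives a vector $o_i(\xi)\in\ker\pi$. It is $k$-linear in $\xi$, and it lies in
\[V\oplus(N\otimes_HU)\oplus(E\otimes_kU')^5,\]
where the left $H$-subspace $U$ and the $k$-subspace $U'$ of $K$ are fixed and finite-dimensional.

Let $\psi:\tilde W\to(Z\otimes_CK')\oplus(V\otimes_KK')$ be the $K$-linear map that is natural on the first two summands and sends $\iota_j(x)$ to $x\otimes p_j$. Since $\bar t$ and $w$ lie in $C$, the images of the lifts under $\psi$ satisfy the edge relations. Therefore
\begin{equation}\label{lift}\Bigl(\sum x_i\otimes u_i,\ \sum x'_j\otimes u'_j\Bigr)=\sum\psi(o_i(\xi))\,l_i.\end{equation}
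It remains to locate the first components of the $\psi(o_i(\xi))$.

Let $\Theta\s\tilde W$ be the $K$-span of $V$, $N\otimes_HK$, $\iota_1(F_1)$ and $\iota_5(F_6)$. Then $\Theta\cap\ker\pi$ contains the vectors
\begin{equation}\label{folds}\iota_1(x)-xp_1\otimes1\quad(x\in F_1),\qquad\iota_5(x)-xp_5a\otimes a^{-1}\quad(x\in F_6),\end{equation}
which span a space of dimension $f_1+f_6$. By Lemma~\ref{count}(2), the image of $\ker\pi$ in $\tilde W/\Theta$ has dimension at most $3\mu$. By Lemma~\ref{elem}(3), after shrinking we have $o_i(\xi)\in\Theta$ for all $i$ and $\xi$. Thus $o_i(\xi)$ is a combination of vectors \eqref{folds} with coefficients in $U'$, plus an element $o'$ of $\ker\pi$ lying in $V\oplus(N\otimes_HU'')$. Here $U''$ is again fixed and finite-dimensional.

The elements of $N\otimes_HK$ that $\pi$ maps into $V$ form a space of dimension $\varepsilon$. By Lemma~\ref{elem}(1), the second components of all the $o'$ are supported in one $H$-space of dimension $O(\nu)$. The images of the vectors \eqref{folds} under $\psi$ are
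\[x\otimes at_1-xa\otimes t_1\qquad\text{and}\qquad xw\otimes w^{-1}p_5-xp_6\otimes t_6^{-1}a^{-1}.\]
Their left factors lie in the space $Q_0$ from the proof of Lemma~\ref{count}, and $|Q_0|_H\le2\varepsilon$. The lemma now follows from \eqref{lift}.
\end{proof}

\begin{lemma}\label{birth}
Suppose $H$ is sparse in $L$. Then $K$ is sparse in $K\circ_HL$, and $K$ is sparse in the field $M$ of any relation square.
\end{lemma}
\begin{proof}
In the first case put $K'=K$ and $C=H$, so that $M=K'\circ_CL$ in both cases. We may assume that $K$ is sparse in $K'$. This is trivial in the first case. In the second it follows from the first, since $K'=K\circ_kk(\bar t)$ by Lemmas~\ref{coprod}(2) and~\ref{unique}.

Let $u_1,\dots,u_p\in M$ be left $K$-independent. Let $Y$ be the $M$-space with generators $e_1,\dots,e_p$ and the one relation $\sum e_ju_j$, and let $V_0=\sum e_jK$. Let $V$ be a $K$-subspace of $X$ and $\nu=|V|_K$. Let $\R$ be a finite-dimensional $k$-space of $M$-linear maps $\xi:Y\to X$ with $\xi(V_0)\s V$. We must show that $\dim\R=O(\nu)$.

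Let $(V_1,W_1)$ be the closure of $(V_0K',0)$ for $K'\circ_CL$, and let $Z_1=V_1\cap W_1$. Let $Z_2\s Z_1$ be the support of the kernel of $Z_1\otimes_CK'\to V_1/V_0K'$. Then
\[|V_0+Z_2|_{K'}-|Z_2|_C=|V_0+Z_1|_{K'}-|Z_1|_C,\]
and hence
\[\delta(V_0K'+Z_2K',Z_2L)\le|V_0+Z_2|_{K'}+|Z_2|_L-|Z_2|_C\le\delta(V_1,W_1).\]
By minimality, $V_1=V_0K'+Z_2K'$ and $W_1=Z_2L$. Equality then holds throughout, so $Z_2=Z_1$. By Lemmas~\ref{closure}(2) and~\ref{euler}, all the $\xi(Z_1)$ lie in a $C$-space $Z$ with $|Z|_C=O(\nu)$.

We claim that there are vectors $z_1,\dots,z_q$ spanning $Z_1$ over $C$ and a finite set $\Phi\s C$, both independent of $X$, and an $H$-space $Q$ with $|Q|_H=O(\nu)$, such that
\[\xi(z_i)\in\sum_{f\in\Phi}Qf\qquad\text{for all $i$ and all $\xi\in\R$}.\]
If $C=H$, take $Q=Z$. Otherwise apply Lemma~\ref{local} to finitely many relations that span the kernel above. Then contract these relations with left $C$-linear functionals $K'\to C$. Finitely many of the resulting vectors span $Z_2=Z_1$, and they are as required.

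Write $\xi(z_i)=\sum_fq_{if}f$, with $q_{if}\in Q$ depending $k$-linearly on $\xi$. Let $V^+=V+QK$. We try to lift $\xi$ to a map $Y\to V^+\otimes_KM$ by
\[e_j\mapsto\xi(e_j)\otimes1,\qquad z_i\mapsto\sum_fq_{if}\otimes f.\]
By Lemma~\ref{euler}, $Y$ is presented by finitely many $K'$-linear relations among the $e_j$ and $z_i$, and finitely many $L$-linear relations among the $z_i$. A relation of the first kind evaluates to an element of $\ker(V^+\otimes_KU\to X)$ for a fixed $U\s K'$. One of the second kind evaluates to the image of an element of $\ker(Q\otimes_HU'\to X)$ for a fixed $U'\s L$. By sparseness, these kernels have dimension $O(\nu)$ over $k$.

So the lift exists for all $\xi$ in a subspace of $\R$ of codimension $O(\nu)$. When it exists, $\sum\xi(e_j)\otimes u_j=0$ in $V^+\otimes_KM$, and therefore $\xi=0$.
\end{proof}

\subsection{Proof of the amalgamation lemma}
Part (1) of Lemma~\ref{main} follows from Lemmas~\ref{coprod}(3), \ref{regular}, \ref{monotone} and~\ref{birth}. Part (2) was proved in Subsection~\ref{sub31}.

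\begin{proof}[Proof of Lemma~\ref{main}\textup{(3)}]
Let $K_1=H(u)$ and $L_1=K_1\circ_HL$. By parts (1) and (2), $K_1$ is sparse in $L_1$, and $v_0,\dots,v_6\in L_1$ are free over $K_1$. Since $a\in K\setminus K_1$, we can form the relation square $(K_1,K,L_1,M)$. The required equation holds in $M$. By Lemmas~\ref{monotone} and~\ref{birth}, the square $(H,K,L,M)$ is monotone and $K$ is sparse in $M$. It remains to prove that this square is conservative.

Suppose we are given derivations of $K$ and $L$ into an $M$-bimodule, both vanishing on $H$. Let $J$ be the formal Leibniz expansion of $av_1a\cdots av_6av_0$, read as a word in $y$, $a$ and the syllables $u^e$. \emph{If $J=0$, the two derivations extend to $M$.} Indeed, extend them first to $L_1$. Then extend the derivation of $K$ to $K'$, giving $t_j$ the value already assigned to $v_j$. As $J=0$, the two extensions agree on $v_0$, hence on $C$.

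First let $H\s H'\s L$, and suppose $z\in(K(H')\cap L)\setminus H'$. Take $d:L\to M\otimes_{H'}M$ and the zero derivation of $K$. They extend to $M$ modulo the sub-bimodule generated by $J$, and the extension vanishes on $K(H')$. So $dz=\tau\cdot J$ for some $\tau$. As $dz\ne0$, the rank $r$ of $\tau$ is positive and $y\notin H'$. This is an identity with $7mr+1$ terms, whose left and right factors include seven chains of width $r$. Lemmas~\ref{pivot} and~\ref{expand} give $14mr-O(\sqrt m\,r)\le7mr+1$, which is false for large $m$.

Now let $H\s H'\s K$, and suppose $z\in(L(H')\cap K)\setminus H'$. Take $d:K\to M\otimes_{H'}M$ and the zero derivation of $L$. Again $dz=\tau\cdot J$, where $\tau$ has rank $r>0$ and left support $T$, say. There are two cases.

Suppose $u\in H'$. Then $a\notin H'$, and the identity has $7r+1$ terms. Its left factors span $\sum_jTp_jK$, whose dimension exceeds $6r$ by Lemma~\ref{euler}. The same holds on the right, contradicting Lemma~\ref{pivot}.

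Suppose $u\notin H'$. Of two consecutive powers of $u$, at least one lies outside $H'$. So the number $m'$ of syllables $u^e\notin H'$ is at least $3m$, and the identity has at most $(m'+8)r$ nonzero terms. The left factors attached to all $7m$ syllables span $Sy$, where $S$ is a sum of seven chains of width $r$. By Lemma~\ref{expand}, $|Sy|_{K_1}\ge7mr-O(\sqrt m\,r)$. Each chain spans an $L_1$-space of dimension at most $r$. So Lemma~\ref{monotone} gives $|Sy|_{K_1}-|Sy|_K\le\frac32\cdot7r$.

Discarding the syllables that lie in $H'$, we see that the left factors span a $K$-space of dimension at least $m'r-O(\sqrt m\,r)$. So do the right factors, the ends of the seven words changing the count by only $O(r)$. Lemma~\ref{pivot} now gives $2m'r-O(\sqrt m\,r)\le(m'+8)r$, which is false for large $m$.
\end{proof}

\section{The input from set theory}\label{sec4}
A map $\rho:[\kappa]^2\to\theta$ is \emph{subadditive} if, whenever $\alpha<\beta<\gamma<\kappa$,
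\[\rho(\alpha,\gamma)\le\max\{\rho(\alpha,\beta),\rho(\beta,\gamma)\}\quad\text{and}\quad\rho(\alpha,\beta)\le\max\{\rho(\alpha,\gamma),\rho(\beta,\gamma)\}.\]
The following is a weakening of Theorems 4.3 and 4.5 of \cite{PR25}, in the numbering of the first arXiv version. It rests on Todorcevic's walks on ordinals \cite{Tod07}.

\begin{fact}\label{colors}
Let $\kappa=\lambda^+$, where $\lambda$ is infinite. Suppose that $\lambda$ is regular or that $\square(\kappa)$ holds. Then there are an infinite regular cardinal $\theta\le\lambda$, a subadditive map $\rho:[\kappa]^2\to\theta$, and a coloring $\chi:[\kappa]^2\to\lambda$ with the following property. For all $A\in[\kappa]^\kappa$, $i<\theta$ and $\tau<\lambda$, there are $\alpha<\gamma$ in $A$ with $\rho(\alpha,\gamma)>i$ and $\chi(\alpha,\gamma)=\tau$.
\end{fact}

Fix such maps. Put $I^\gamma_{<i}=\{\alpha<\gamma\mid\rho(\alpha,\gamma)<i\}$, and define $I^\gamma_{\le i}$ similarly. Well-order $\gamma$ by comparing the pairs $(\rho(\alpha,\gamma),\alpha)$ lexicographically. An initial segment of this order will be called a \emph{$\gamma$-segment}. If $I\ne\gamma$ is a $\gamma$-segment, its \emph{next} ordinal is the first element of $\gamma\setminus I$ in this order.

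\begin{lemma}\label{segments}
Let $I$ be a $\gamma$-segment.
\begin{enumerate}
\item If $\beta\in I$, then $I\cap\beta$ is a $\beta$-segment.
\item If $\alpha$ is the next ordinal of $I$ and $i=\rho(\alpha,\gamma)$, then $I\supseteq I^\gamma_{<i}$ and $I\cap\alpha=I^\alpha_{\le i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $I\ne\gamma$, so that $I=I^\gamma_{<i}\cup(I^\gamma_{\le i}\cap\alpha)$ with $\alpha$ and $i$ as in (2). By subadditivity, $\rho(\beta,\gamma)\le j$ implies $I^\gamma_{\le j}\cap\beta=I^\beta_{\le j}$. This gives (2). If $\beta\in I$ and $\rho(\beta,\gamma)<i$, it gives $I\cap\beta=I^\beta_{<i}\cup(I^\beta_{\le i}\cap\alpha)$. If $\beta\in I$ and $\rho(\beta,\gamma)=i$, it gives $I\cap\beta=I^\beta_{\le i}$.
\end{proof}

\section{A construction of a steep division ring}\label{sec5}
\begin{theorem}\label{core}
Let $\kappa=\lambda^+$ be as in Fact~\ref{colors}, and let $B$ be a $k$-regular field of size at most $\lambda$. Then $B$ extends to a field $D$ of size $\kappa$, with center $k$, such that $D^\times$ is steep.
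\end{theorem}

\subsection{What will be maintained}
The field $D$ will be generated over $B$ by elements $x_\gamma$ for $\gamma<\kappa$. For $F\s\kappa$ we write $D_F=B(x_\alpha\mid\alpha\in F)$. For every $\gamma<\kappa$ and every $\gamma$-segment $I$ we shall ensure:
\begin{enumerate}
\item[(a)] $D_{I\cup\{\gamma\}}$ is $k$-regular, $D_I$ is sparse in it, and $x_\gamma\notin D_I$;
\item[(b)] if $\alpha$ is the next ordinal of $I$, then $(D_I,D_{I\cup\{\alpha\}},D_{I\cup\{\gamma\}},D_{I\cup\{\alpha,\gamma\}})$ is a good square.
\end{enumerate}

Fix surjections $h_\gamma:\lambda\to\gamma+1$. A \emph{code} is a formal rational expression with constants from $B$ and variables indexed by $\lambda$. To \emph{read it at $\gamma$} is to substitute $x_{h_\gamma(\xi)}$ for the $\xi$-th variable. There are $\lambda$ codes, and every element of $D_{\gamma+1}$ is the value of a code read at $\gamma$.

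An \emph{instruction} is either the word ``free'', or a tuple consisting of four codes and a positive integer $m$. We regard $\chi$ as a map onto the set of instructions.

\subsection{The recursion}
Suppose $D_\gamma$ has been built and is $k$-regular. We define fields $L_I\supseteq D_I$ by recursion on the $\gamma$-segments $I$. Let $L_\emptyset=B(x_\gamma)$, where $x_\gamma$ is free over $B$. This is $B\circ_kk(x_\gamma)$, so $B$ is sparse in it. At limit stages take unions.

Let $\alpha$ be the next ordinal of $I$, and put
\[H=D_I,\qquad K=D_{I\cup\{\alpha\}},\qquad L=L_I.\]
Suppose that $\chi(\alpha,\gamma)$ consists of four codes and an integer $m$, and that all of the following hold.
\begin{itemize}
\item Read at $\gamma$, the first two codes involve only generators indexed by $I\cup\{\gamma\}$, and have values $y\in L\setminus H$ and $g\in H^\times$.
\item Read at $\alpha$, the other two involve only generators indexed by $I\cup\{\alpha\}$, and have values $u,a\in K$. No positive power of $u$ lies in $H$, and $a\notin H(u)$.
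\item The element $y$ is $c$-sparse over $H$ for some $c$ with $m\ge m(c)$.
\end{itemize}
Then let $L_{I\cup\{\alpha\}}$ be the field $M$ of Lemma~\ref{main}(3). In all other cases let $L_{I\cup\{\alpha\}}=K\circ_HL$.

Finally let $D_{\gamma+1}=L_\gamma$, so that $L_I=D_{I\cup\{\gamma\}}$. At limit ordinals $\gamma$ take unions, and let $D=D_\kappa$.

Lemma~\ref{main} gives (b), and it gives (a) at successor stages. By conservativity, an element of $L_I\setminus D_I$ stays outside $D_J$ for all longer $\gamma$-segments $J$. So only sparseness at limit stages needs proof.

\begin{lemma}\label{limit}
Let $I\s J$ be $\gamma$-segments. Every $D_I$-subspace $N$ of an $L_J$-space satisfies
\[\df_{L_I/D_I}(N)\le2\df_{L_J/D_J}(ND_J).\]
Consequently, an element of $L_I$ that is $c$-sparse over $D_I$ is $2c$-sparse over $D_J$, and $D_J$ is sparse in $L_J$.
\end{lemma}
\begin{proof}
We show by induction on $J$ that $\Psi_{L_I/D_I}(N)\le\Psi_{L_J/D_J}(ND_J)$, which gives the inequality. The successor step is monotonicity. If $J$ is a limit, choose a shorter segment $J'\supseteq I$ with $|N|_{D_{J'}}=|N|_{D_J}$ and $|N|_{L_{J'}}=|N|_{L_J}$. Extending scalars to $D_J$ preserves the dimension of each $D_{J'}$-subspace $P$ of $ND_{J'}$, and $|P|_{L_J}\le|P|_{L_{J'}}$. So $\Psi$ does not decrease from $J'$ to $J$.

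Now let $u_1,\dots,u_p\in L_I$ be left $D_J$-independent, and let $V$ be a $D_J$-subspace of an $L_J$-space. Any finite-dimensional $k$-space of solutions of $\sum z_ju_j=0$ in $V$ has its entries in a $D_I$-subspace $N\s V$. So a bound $c\df_{L_I/D_I}(N)$ at stage $I$ yields the bound $2c\df_{L_J/D_J}(V)$ at stage $J$. If $J$ is a limit, every finite tuple from $L_J$ lies in some earlier $L_I$. The same argument applies on the left.
\end{proof}

This completes the construction. By (a), $x_\gamma\notin D_\gamma$. Each $D_\gamma$ with $\gamma<\kappa$ has size at most $\lambda$, so $D$ has size $\kappa$. Also by (a), $D_\gamma$ is sparse in $D_{\gamma+1}$. So $x_\gamma$ commutes with no element of $D_\gamma\setminus k$, and the center of $D$ is $k$.

\subsection{Verification}
The next lemma says that what holds when an element is created still holds when that element is called upon.

\begin{lemma}\label{persist}
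Let $\alpha$ be the next ordinal of a $\gamma$-segment $I$, and let $J\s I\cap\alpha$ be an $\alpha$-segment. If $D_J\s H'\s D_{J\cup\{\alpha\}}$, then $D_I(H')\cap D_{J\cup\{\alpha\}}=H'$.
\end{lemma}
\begin{proof}
We pass from $J$ to $I$ along a continuous increasing sequence of sets $I_\xi$, adding one ordinal at a time. First run through the $\alpha$-segments from $J$ to $I\cap\alpha$. Then add the ordinals $\beta\in I$ above $\alpha$ in increasing order. For such a $\beta$, Lemma~\ref{segments} shows that both $I\cap\beta$ and $(I\cap\beta)\cup\{\alpha\}$ are $\beta$-segments.

So at every step, the fields indexed by $I_\xi$, $I_\xi\cup\{\alpha\}$, $I_{\xi+1}$ and $I_{\xi+1}\cup\{\alpha\}$ form one of the squares in (b), in one of its two orientations. By conservativity, $D_{I_{\xi+1}}(H')\cap D_{I_\xi\cup\{\alpha\}}=D_{I_\xi}(H')$. The lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
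Let $X\s D^\times$ have size $\kappa$. Choose $A\in[\kappa]^\kappa$ and elements $y_\gamma\in X\cap(D_{\gamma+1}\setminus D_\gamma)$ for $\gamma\in A$. Thin out $A$, using Lemma~\ref{limit}, to find one code, one $i_0<\theta$ and one integer $c$ such that for all $\gamma\in A$:
\begin{itemize}
\item read at $\gamma$, the code gives $y_\gamma$ and involves only generators indexed by $I^\gamma_{\le i_0}\cup\{\gamma\}$;
\item $y_\gamma$ is $c$-sparse over $D_I$ for every $\gamma$-segment $I\supseteq I^\gamma_{\le i_0}$.
\end{itemize}
Fix $m=m(c)$, and form the words $v_i$ with this $m$.

Let $A'$ be the set of $\gamma\in A$ for which some $\alpha\in A\cap\gamma$ satisfies $\rho(\alpha,\gamma)>i_0$ and $\chi(\alpha,\gamma)=\text{``free''}$. By Fact~\ref{colors}, $A\setminus A'$ has size less than $\kappa$. For $\gamma\in A'$, fix such an $\alpha=\alpha_\gamma$, and let $I$ be the $\gamma$-segment whose next ordinal is $\alpha$. By Lemma~\ref{segments}(2), $y_\gamma\in D_{I\cup\{\gamma\}}$ and $y_\alpha\in D_{I\cup\{\alpha\}}$.

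No positive power of $y_\alpha$ lies in $D_\alpha$, because $D_\alpha$ is sparse in $D_{\alpha+1}$. By Lemma~\ref{persist}, none lies in $D_I$. The amalgam at this step was free, so by Lemma~\ref{main}(2) the elements
\[u_\gamma=v_0(y_\gamma,y_\alpha),\qquad a_\gamma=v_1(y_\gamma,y_\alpha)\]
are free over $D_{J_\gamma}$, where $J_\gamma=I\cup\{\alpha\}$. In particular, no positive power of $u_\gamma$ lies in $D_{J_\gamma}$, and $a_\gamma\notin D_{J_\gamma}(u_\gamma)$. Thin out $A'$ so that $\rho(\alpha_\gamma,\gamma)$ has a constant value $i_1$, and so that $u_\gamma$ and $a_\gamma$ have constant codes involving only generators indexed by $J_\gamma\cup\{\gamma\}$.

Now let $g\in D^\times$. Find $A''\in[A']^\kappa$, an ordinal $i_2\ge i_1$ below $\theta$, and a code that gives $g$ when read at any $\gamma\in A''$, using only generators indexed by $I^\gamma_{\le i_2}$. By Fact~\ref{colors}, there are $\alpha<\gamma$ in $A''$ such that $\rho(\alpha,\gamma)>i_2$ and $\chi(\alpha,\gamma)$ consists of our codes for $y$, $g$, $u$, $a$ and the integer $m$.

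Let $I$ be the $\gamma$-segment whose next ordinal is $\alpha$. Then $I\supseteq I^\gamma_{\le i_2}$ and $I\cap\alpha\supseteq J_\alpha$. So the four codes have the values $y_\gamma$, $g$, $u_\alpha$ and $a_\alpha$ at this step, and $g\in D_I$. By Lemma~\ref{persist}, no positive power of $u_\alpha$ lies in $D_I$, and $a_\alpha\notin D_I(u_\alpha)$. Also $y_\gamma$ is $c$-sparse over $D_I$. Hence the instruction was carried out, and
\[g=a_\alpha v_1a_\alpha v_2\cdots a_\alpha v_6a_\alpha v_0,\qquad\text{where }v_i=v_i(y_\gamma,u_\alpha).\]
Substituting the words for $u_\alpha$ and $a_\alpha$, we have written $g$ as a product of $n$ elements of $X$, where $n$ depends only on $m$. Since $m$ was fixed before $g$, we conclude that $X^n=D^\times$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thma} and~\ref{thmb}]
Apply Theorem~\ref{core} with $B=k$. A subring or a subgroup of full size contains $X^n=D^\times$ for a suitable $X$, so it is not proper. In the constructible universe, $\square(\lambda^+)$ holds for every infinite $\lambda$ by \cite{Jen72}.
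\end{proof}

\begin{corollary}
Let $D$ be as in Theorem~\ref{core}. Then $D^\times/k^\times$ is a simple J\'onsson group, and every isometric action of $D^\times$ on a metric space has bounded orbits.
\end{corollary}
\begin{proof}
A noncentral element has a proper centralizer, which has size at most $\lambda$. So it has $\kappa$ conjugates, and these generate $D^\times$. Thus the quotient is simple, and it is J\'onsson because $D^\times$ is.

Given an isometric action and a point, there is an integer $r$ such that the set $X$ of elements moving that point by at most $r$ has size $\kappa$. If $X^n=D^\times$, then no element moves the point by more than $nr$.
\end{proof}

\end{document}
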